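\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\p{\mathfrak{p}}
\def\eps{\varepsilon}
\DeclareMathOperator*{\Avg}{\mathbb{E}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rad}{rad}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{On the least prime of simple reduction of an abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

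\begin{document}

\begin{abstract}
Let $A$ be an abelian variety over a number field whose geometric endomorphism algebra is a field, and let $N$ be the product of the bad and ramified primes. Under the generalized Riemann hypothesis, we show that $A$ has absolutely simple reduction at a prime of norm at most $(\log N)^{2+o(1)}$, whatever its height. When $A$ has full symplectic monodromy, we also show that its mod $\ell$ Galois representation is surjective for some $\ell\leq(\log\log N)^{2+o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety of dimension $g\geq1$ over a number field $K$ of degree $d$. For each prime number $\ell$, the Galois action on the torsion points of $A$ yields representations
\[
\bar\rho_{\ell}\colon\Gal(\overline K/K)\longrightarrow\GL_{2g}(\F_\ell)
\quad\text{and}\quad
\rho_{\ell}\colon\Gal(\overline K/K)\longrightarrow\GL_{2g}(\Z_\ell).
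\]
We write $N$ for the product of the prime numbers that divide $30$, ramify in $K$, or lie below a prime of bad reduction for $A$. (The factor $30$ only serves to make $\log\log N>1$.) A prime $\p$ of $K$ has norm $q_\p$. If $\p\nmid N\ell$, then $\rho_\ell$ is unramified at $\p$, and the characteristic polynomial $P_\p\in\Z[T]$ of $\rho_\ell(\Frob_\p)$ is independent of $\ell$. The way in which $P_\p$ factors governs the way in which the reduction $A_\p$ splits up to isogeny.

Suppose that $\End(A_{\overline K})\otimes\Q$ is a field. Murty and Patankar \cite{MP} conjectured that $A_\p$ is then simple for almost all $\p$, where one must first allow a finite extension of $K$. Cases of this were proved by Chavdarov \cite{Ch} and Achter \cite{Ac09}, and Zywina \cite{Zy14} deduced it from the Mumford--Tate conjecture. Upper bounds for the number of exceptions are given in \cite{Ac12,Zy14,Wa}. Their implied constants depend on $A$, so they do not say how long one must wait for the first simple reduction. This is the question that we address.

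For elliptic curves, questions of this kind have answers in terms of $N$ under the generalized Riemann hypothesis for Dedekind zeta functions (GRH). Serre \cite[Th\'eor\`emes 21 and 22]{Se81} showed that two non-isogenous curves over $\Q$ without complex multiplication are told apart by a prime of size $(\log N)^{2+o(1)}$, and that for such a curve $\bar\rho_\ell$ is surjective once $\ell>(\log N)^{1+o(1)}$. These bounds were sharpened in \cite{LV,MW}. What makes them possible is that the relevant properties of $P_\p$ amount to the nonvanishing of a polynomial in its coefficients.

Irreducibility is not such a property. It is usually proved by reducing $P_\p$ modulo primes $\ell$ at which $\bar\rho_\ell$ has large image, and in higher dimension the known ways of finding such $\ell$ involve the Faltings height $h(A)$. They rest on the estimates of Masser and W\"ustholz \cite{MaWu}; see Lombardo \cite{Lo} and Zywina \cite{Zy19}. Under GRH, \cite[Theorem 1.4]{Zy19} shows that the image is large when
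\[
\ell\geq c\cdot\max\{d,\,h(A),\,\log N\}^{\gamma},
\]
where $c$ and $\gamma$ depend on $g$. Even with an inequality $h(A)\ll\log N$ of Szpiro type, this only reaches primes beyond $(\log N)^\gamma$. For typical abelian surfaces over $\Q$, Serre's modularity conjecture gives a bound without the height, but it is exponential in a power of the conductor \cite{BBK}. For a general abelian variety of dimension $g\geq3$, we know of no earlier bound in terms of $N$ alone, either for the least prime of simple reduction or for the least surjective prime.

Our main result bounds the first of these, with the same exponent as in Serre's theorem. It applies to every abelian variety and does not assume the Mumford--Tate conjecture. To state it, write $A_{\overline K}\sim A_1^{n_1}\times\cdots\times A_s^{n_s}$ with the $A_i$ simple and pairwise non-isogenous. Let $m_i^2$ be the dimension of $\End(A_i)\otimes\Q$ over its center.

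\begin{theorem}\label{main}
Assume GRH. There is a prime $\p\nmid N$ of $K$ with
\[
q_\p\ll_{g,d}(\log N)^2(\log\log N)^{24g^2+8}
\]
such that $A_\p$ is isogenous over $\overline\F_\p$ to $B_1^{m_1n_1}\times\cdots\times B_s^{m_sn_s}$, where the $B_i$ are simple and pairwise non-isogenous and $\dim B_i=(\dim A_i)/m_i$. In particular, if $\End(A_{\overline K})\otimes\Q$ is a field, then $A_\p$ is absolutely simple.
\end{theorem}

The splitting in Theorem \ref{main} is the generic one found by Zywina \cite[Theorem 1.4]{Zy14}. The exponent $2$ cannot be lowered below $1$; see \S\ref{example}.

Our second result concerns the primes $\ell$. We say that a principally polarized $A$ has \emph{big monodromy} if $\bar\rho_\ell$ has image $\GSp_{2g}(\F_\ell)$ for all sufficiently large $\ell$. By a theorem of Serre \cite{Se00}, this holds when $\End(A_{\overline K})=\Z$ and $g$ is $2$, $6$, or odd.

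\begin{theorem}\label{surj}
Assume GRH, and let $A$ be principally polarized with big monodromy. For every $y\geq2$,
\[
\#\{\ell\leq y:\ \bar\rho_\ell\text{ is not onto }\GSp_{2g}(\F_\ell)\}\ll_{g,d}\sqrt y\,\log(y\log N).
\]
In particular, $\bar\rho_\ell$ is surjective for some prime $\ell\ll_{g,d}(\log\log N\cdot\log\log\log N)^2$.
\end{theorem}

The method does not use the geometry of abelian varieties, and it gives the following uniform irreducibility theorem.

\begin{theorem}\label{irred}
Assume GRH. Let $N$ be any positive integer divisible by $30$ and by the primes that ramify in $K$, and let $X$ be smooth and projective over $\mathcal O_K[1/N]$. For $\p\nmid N$, let $P_\p$ be the characteristic polynomial of the geometric Frobenius on $H^i(X_{\overline K},\Q_\ell)$, and let $n\geq1$ be its degree. For each $k\geq1$, the primes for which $P_\p$ has exactly $k$ distinct irreducible factors have a natural density $\delta$. For every $x\geq2$, their proportion among the primes of norm at most $x$ is
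\[
\delta+O_{n,i,d}\left(\log\log N\cdot\left(\frac{(\log N\log\log N)^2}{x}\right)^{\eta}\right),
\]
where $\eta>0$ depends only on $n$. The same holds for the primes at which $P_\p$ has a splitting field of degree $k$.
\end{theorem}

All three theorems come from one observation. The factorization of $P_\p$ modulo $\ell$ is a Frobenius condition on $\p$ when $\ell$ is fixed, and on $\ell$ when $\p$ is fixed. Average over $q_\p\leq x$ and $\ell\leq y$. The Chebotarev density theorem shows that the result hardly depends on $x$ when $x$ exceeds a power of $y$, and hardly depends on $y$ when $y$ exceeds a power of $\log x$. These ranges overlap, so we may enlarge $x$ and $y$ in turn and let both tend to infinity. The average at the smallest scale is therefore already close to its limit. Results that hold only for ``$\ell$ sufficiently large'' suffice to identify that limit, and their thresholds never enter the estimates.

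The use of auxiliary primes $\ell$ to study $P_\p$ goes back to Chavdarov \cite{Ch}, and was developed by Kowalski \cite{Ko} and Zywina \cite{Zy14}. Breuillard and Varj\'u \cite{BV} prove irreducibility under GRH by exchanging an average over polynomials with an average over primes. In these works, equidistribution modulo the auxiliary primes is established first. What is new here is the iteration, which needs no knowledge of the image of $\bar\rho_\ell$ for the small primes $\ell$ that it uses.

The paper is organized as follows. We collect the qualitative facts about monodromy groups in \S\ref{mono} and the analytic input in \S\ref{cheb}. In \S\ref{scale}, we carry out the iteration and prove Theorem \ref{irred}. Theorems \ref{main} and \ref{surj} are proved in \S\ref{least} and \S\ref{nonsurj}, respectively.

We end with two remarks. First, Theorem \ref{surj} does not bound the \emph{largest} nonsurjective prime, since an average cannot see a single very large $\ell$. Second, proofs of GRH have recently been announced (see, for instance, \cite{ERH}), which would make our results unconditional. We retain it as a hypothesis. We expect that a fixed zero-free half-plane, as in \cite{FSW}, would suffice at the cost of larger exponents.

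\section{Known results on monodromy groups}\label{mono}

Let $G_\ell$ be the Zariski closure of the image of $\rho_\ell$ in $\GL_{2g}$ over $\Q_\ell$, and let $\mathcal G_\ell$ be its closure over $\Z_\ell$. By work of Serre, all the $G_\ell$ become connected over a finite extension of $K$ that has degree bounded in terms of $g$ and is unramified at the primes of good reduction \cite[\S\S1.1 and 2.2]{Zy19}. Every endomorphism of $A$ is defined over this extension. Let $E=E_1\times\cdots\times E_s$ be the center of $\End(A_{\overline K})\otimes\Q$, where the field $E_i$ corresponds to $A_i$.

\begin{theorem}\label{known}
Suppose that the groups $G_\ell$ are connected.
\begin{enumerate}
\item\label{k1} The group $G_\ell$ is reductive. Over $\overline\Q_\ell$, its tautological representation is
\[
\bigoplus_{i=1}^s\ \bigoplus_{\sigma\colon E_i\to\overline\Q_\ell}V_\sigma^{\oplus m_in_i},
\]
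where the $V_\sigma$ are irreducible and pairwise non-isomorphic, and $E_i$ acts on the $\sigma$-summand through $\sigma$.
\item\label{k2} The Weyl group acts transitively on the weights of each $V_\sigma$.
\item\label{k3} For a set of primes $\p$ of density one, $\rho_\ell(\Frob_\p)$ generates a Zariski dense subgroup of a maximal torus of $G_\ell$.
\item\label{k4} For all sufficiently large $\ell$, the group scheme $\mathcal G_\ell$ is reductive, and the image of $\rho_\ell$ has index in $\mathcal G_\ell(\Z_\ell)$ bounded independently of $\ell$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (\ref{k1}) follows from Faltings's theorem \cite{Fa}. Part (\ref{k2}) holds because the highest weights are minuscule \cite[Corollary 5.11]{Pi}. Part (\ref{k3}) is due to Serre; see \cite[Theorem 1.2]{LP}. Part (\ref{k4}) is due to Serre and Wintenberger \cite{Wi}; see also \cite[Theorem 1.2]{Zy19}.
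\end{proof}

By (\ref{k1}) and (\ref{k2}), each $V_\sigma$ has weights of multiplicity one, and these form a single Weyl orbit $\Omega_\sigma$. Distinct $\sigma$ give distinct highest weights, and hence disjoint orbits. The total number of distinct weights is therefore
\begin{equation}\label{n0}
n_0\coloneqq\sum_{i=1}^s\frac{2\dim A_i}{m_i}.
\end{equation}

We shall also count maximal tori. Let $G$ be a connected reductive group over $\F_\ell$ with Weyl group $W$, and let $\phi$ be the Frobenius acting on the characters of a fixed maximal torus defined over $\F_\ell$. Each maximal torus over $\F_\ell$ is $G(\F_\ell)$-conjugate to a twist $T_w$ with $w\in W$, on whose characters the Frobenius acts as $w\phi$. If $h$ is a function on these tori that is invariant under conjugation by $G(\F_\ell)$, then
\begin{equation}\label{weyl}
\sum_{T}\frac{|T(\F_\ell)|}{|G(\F_\ell)|}\,h(T)=\frac1{|W|}\sum_{w\in W}h(T_w).
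\end{equation}
This follows from \cite[Propositions 3.3.3 and 3.3.6]{Ca}.

\section{The effective Chebotarev density theorem}\label{cheb}

We use the theorem of Lagarias and Odlyzko \cite{LO} in the form given by Serre. We write $d_L$ for the absolute discriminant of a number field $L$.

\begin{theorem}\label{ecdt}
Assume GRH. Let $L/F$ be a Galois extension of number fields with group $\Delta$, and let $C\subseteq\Delta$ be a conjugacy class. For $x\geq2$, the number of unramified primes of $F$ with norm at most $x$ and Frobenius class $C$ is
\[
\frac{|C|}{|\Delta|}\Big(\Li(x)+O\big(\sqrt x\,(\log d_L+[L:\Q]\log x)\big)\Big),
\]
with an absolute implied constant.
\end{theorem}

\begin{proof}
See \cite[Th\'eor\`eme 4]{Se81}.
\end{proof}

The discriminant is controlled by the ramified primes. If $L/\Q$ is Galois, then
\begin{equation}\label{disc}
\log d_L\leq[L:\Q]\big(\log\rad(d_L)+\log[L:\Q]\big);
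\end{equation}
see \cite[Proposition 6]{Se81} or \cite[Lemma 7]{MW}. Below, $\Avg$ denotes the unweighted average over a finite set, with the empty average taken to be $0$.

\begin{corollary}\label{avg}
Assume GRH. Let $[F:\Q]\leq d$, and let $L/F$ be Galois with group $\Delta$ of order at most $n$. Let $R\geq2$ be an integer divisible by every prime that ramifies in $L/\Q$. Let $\varphi\colon\Delta\to[0,1]$ be a class function with mean $\bar\varphi$. Let $\psi$ be a $[0,1]$-valued function on the primes of $F$ such that $\psi(\p)=\varphi(\Frob_\p)$ whenever $\p\nmid R$. Then, for $x\geq2$,
\[
\Avg_{q_\p\leq x}\psi(\p)=\bar\varphi+O_d\big(n\,x^{-1/2}\log x\,\log(nRx)\big).
\]
\end{corollary}

\begin{proof}
The Galois closure of $L/\Q$ has degree at most $d!\,n^d$ and is unramified outside $R$. Its root discriminant is at least that of $L$, so (\ref{disc}) gives $\log d_L\ll_dn\log(nR)$. At most $d\log_2R$ primes of $F$ divide $R$. Summing Theorem \ref{ecdt} over the classes, we obtain
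\begin{equation}\label{sum}
\sum_{q_\p\leq x}\psi(\p)=\bar\varphi\,\Li(x)+O_d\big(n\sqrt x\,\log(nRx)\big).
\end{equation}
This also holds with $\psi=1$. If the error in (\ref{sum}) is less than $\Li(x)/2$, we divide the two estimates. Otherwise the asserted error is $\gg_d1$, and there is nothing to prove.
\end{proof}

\section{An effective irreducibility theorem}\label{scale}

In this section, $N$ is any positive integer divisible by $30$ and by the primes that ramify in $K$. We put
\begin{equation}\label{eps}
\eps(y)\coloneqq y^{-1/2}\,\log y\,\log(y\log N),\qquad\text{so that}\qquad \eps(y)\ll y^{-1/3}\log\log N\quad(y\geq2).
\end{equation}

\subsection{Doubly Frobenian functions}

Let $m$ and $t$ be positive integers. Consider a function $f(\p,\ell)\in[0,1]$ of a prime $\p$ of $K$ and a prime number $\ell$. We call $f$ \emph{doubly Frobenian of type $(m,t)$} if it has the following two properties.
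\begin{enumerate}
\item[(a)] For each $\ell$, there is a Galois extension $K_\ell/K$ of degree at most $\ell^m$, unramified outside $N\ell$, such that for $\p\nmid N\ell$ the value $f(\p,\ell)$ depends only on the Frobenius class of $\p$ in $K_\ell/K$.
\item[(b)] For each $\p$, there are a positive integer $D_\p\leq q_\p^{\,t}$ and a Galois extension $L_\p/\Q$ of degree at most $t$, unramified outside $D_\p$, such that for $\ell\nmid D_\p$ the value $f(\p,\ell)$ depends only on the Frobenius class of $\ell$ in $L_\p/\Q$.
\end{enumerate}
The Chebotarev density theorem then allows us to define
\[
u(\p)\coloneqq\lim_{y\to\infty}\Avg_{\ell\leq y}f(\p,\ell)
\quad\text{and}\quad
v(\ell)\coloneqq\lim_{x\to\infty}\Avg_{q_\p\leq x}f(\p,\ell).
\]

Property (b) will always be checked by means of the next lemma.

\begin{lemma}\label{roots}
Let $Q\in\Z[T]$ be monic of degree at most $n$, with complex roots of absolute value at most $B\geq1$. There is a positive integer $D(Q)\leq(2B)^{n^2}$ such that the following hold for $\ell\nmid D(Q)$.
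\begin{enumerate}
\item The splitting field of $Q$ is unramified at $\ell$.
\item Reduction modulo a prime above $\ell$ is a bijection from the distinct roots of $Q$ to its distinct roots in $\overline\F_\ell$, and it carries the Frobenius element to the $\ell$-th power map.
\end{enumerate}
Moreover, the mean over $\ell$ of the number of distinct roots of $Q$ in $\F_\ell$ is the number of distinct irreducible factors of $Q$ over $\Q$.
\end{lemma}

\begin{proof}
Take $D(Q)$ to be the absolute value of the discriminant of the squarefree part of $Q$. The last assertion follows from the Chebotarev density theorem and Burnside's lemma.
\end{proof}

\subsection{Passing between scales}

The following proposition is the heart of the paper.

\begin{proposition}\label{transfer}
Assume GRH, and let $f$ be doubly Frobenian of type $(m,t)$. For each $k\geq1$, there are real numbers $\alpha_k$ and $\beta_k$ such that, for every $y\geq2$,
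\begin{align}
\Avg_{\ell\leq y}v(\ell)^k&=\beta_k+O(\eps(y)),\label{tv}\\
\Avg_{q_\p\leq x}u(\p)^k&=\alpha_k+O(\eps(y)),\qquad\text{where }x=(\log N\log\log N)^2\,y^{2mk+2}.\label{tu}
\end{align}
The implied constants depend only on $d$, $m$, $t$, and $k$. Furthermore, $\alpha_1=\beta_1$.
\end{proposition}

\begin{proof}
Fix positive integers $a$ and $b$, on which implied constants may also depend. Define
\[
M(x,z)\coloneqq\Avg_{\p_1,\dots,\p_a}\ \Avg_{\ell_1,\dots,\ell_b}\ \prod_{i=1}^a\prod_{j=1}^bf(\p_i,\ell_j),
\]
where the $\p_i$ run independently over the primes of norm at most $x$, and the $\ell_j$ over the primes up to $z$. Put $U(x)\coloneqq\lim_{z\to\infty}M(x,z)$ and $V(z)\coloneqq\lim_{x\to\infty}M(x,z)$.

First fix $\ell_1,\dots,\ell_b\leq z$. The average over the $\p_i$ is the $a$-th power of the average of $\psi(\p)=\prod_jf(\p,\ell_j)$. By (a), Corollary \ref{avg} applies to $\psi$, with $L$ the compositum of the $K_{\ell_j}$, with $n=z^{mb}$, and with $R=N\ell_1\cdots\ell_b$. Averaging the result over the $\ell_j$ gives
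\begin{equation}\label{first}
|M(x,z)-V(z)|\ll z^{mb}\,x^{-1/2}\log x\,\log(Nxz).
\end{equation}
Next fix $\p_1,\dots,\p_a$ of norm at most $x$. The average over the $\ell_j$ is the $b$-th power of the average of $\psi(\ell)=\prod_if(\p_i,\ell)$. By (b), Corollary \ref{avg} applies over $\Q$, with $n=t^a$ and $R=2\prod_iD_{\p_i}\leq2x^{ta}$. Hence
\begin{equation}\label{second}
|M(x,z)-U(x)|\ll z^{-1/2}\log z\,\log(xz).
\end{equation}

For $y\geq2$, set
\[
\xi(y)\coloneqq(\log N\log\log N)^2\,y^{2mb+2}.
\]
Suppose that $x=\xi(y)$ and $2\leq z\leq y$. Then
\[
z^{mb}x^{-1/2}\leq\frac1{y\log N\log\log N},\qquad
\log x\ll\log(y\log N)\ll\log y\,\log\log N,
\]
and $\log(Nxz)\ll\log y\,\log N$. Thus (\ref{first}) becomes
\begin{equation}\label{firstb}
|M(\xi(y),z)-V(z)|\ll\frac{(\log y)^2}{y}\qquad(2\leq z\leq y).
\end{equation}

Now let $y\leq z\leq y^2$ and take $x=\xi(y^2)$. We apply (\ref{firstb}) with $y^2$ in place of $y$, and we apply (\ref{second}). Both errors are $O(\eps(y))$, so $V(z)=U(x)+O(\eps(y))$. As $x$ does not depend on $z$, it follows that
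\begin{equation}\label{step}
|V(z)-V(y)|\ll\eps(y)\qquad(y\leq z\leq y^2).
\end{equation}
These errors are summable along the sequence $y,y^2,y^4,\dots$. Indeed, for $y\geq2$,
\[
\sum_{j\geq0}\eps\big(y^{2^j}\big)\leq\eps(y)\sum_{j\geq0}4^j\,2^{-(2^j-1)/2}\ll\eps(y).
\]
Hence (\ref{step}) holds for all $z\geq y$. Since $\eps(y)\to0$, the function $V$ has a limit $\mu$, and
\[
V(y)=\mu+O(\eps(y))\qquad(y\geq2).
\]
Finally, (\ref{second}) and (\ref{firstb}) with $z=y$ and $x=\xi(y)$ give $U(\xi(y))=\mu+O(\eps(y))$.

When $(a,b)=(k,1)$, we have $V(y)=\Avg_{\ell\leq y}v(\ell)^k$, which proves (\ref{tv}). When $(a,b)=(1,k)$, we have $U(x)=\Avg_{q_\p\leq x}u(\p)^k$, which proves (\ref{tu}). For $k=1$ the two cases coincide, so $\alpha_1=\beta_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{irred}]
By Deligne \cite{De}, $P_\p$ lies in $\Z[T]$, is independent of $\ell$, and has roots of absolute value $q_\p^{i/2}$. For $\p\nmid N\ell$, let $f(\p,\ell)$ be $1/n$ times the number of distinct roots of $P_\p$ in $\F_\ell$. Set $f(\p,\ell)=0$ if $\p\mid N\ell$.

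Property (a) holds with $m=n^2$, by reducing a Galois-stable lattice in $H^i(X_{\overline K},\Q_\ell)$ modulo $\ell$. Property (b) is trivial for $\p\mid N$. For the other primes it holds by Lemma \ref{roots}, with $D_\p=q_\p D(P_\p)$ and with $t$ depending only on $n$ and $i$. By the same lemma, $nu(\p)$ is the number of distinct irreducible factors of $P_\p$ when $\p\nmid N$.

Thus $u$ takes values in $\{0,1/n,\dots,1\}$. By Lagrange interpolation, the indicator function of each value is a polynomial in $u$ of degree at most $n$, with coefficients depending only on $n$. We apply (\ref{tu}) and (\ref{eps}) to each of the first $n$ moments, solving for $y$ in terms of $x$. This gives the claim with $\eta=1/(6n^3+6)$. If one of the resulting values of $y$ is less than $2$, the claim is trivial.

For the last assertion, let $f(\p,\ell)$ instead be $1$ if $\p\nmid N\ell$ and $P_\p$ splits into linear factors over $\F_\ell$, and $0$ otherwise. For $\p\nmid N$, the number $1/u(\p)$ is then the degree of the splitting field. So $u$ takes at most $n!+1$ values, and the same argument applies.
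\end{proof}

\section{A bound on the least prime of simple reduction}\label{least}

In \S\ref{typical} we express the conclusion of Theorem \ref{main} in terms of $P_\p$, and in \S\ref{large} we estimate the relevant average for large $\ell$. The proof is completed in \S\ref{complete}.

We replace $K$ by the extension described at the start of \S\ref{mono}. This leaves $N$ unchanged and multiplies $d$ by a factor bounded in terms of $g$. A prime of the larger field lies above a prime of the original field with no greater norm and with the same geometric reduction. Hence we may assume throughout this section that the $G_\ell$ are connected. The factors $A_i$ may then be taken over $K$.

\subsection{Typical primes}\label{typical}

For a monic polynomial $Q$, let $Q^{[j]}$ be the monic polynomial whose roots are the $j$-th powers of those of $Q$. Let $e$ be the least common multiple of the orders of the roots of unity of degree at most $4g^2$ over $\Q$. If a ratio of two roots of $P_\p$ is a root of unity, then its order divides $e$.

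The roots of $P_\p$ are the values of the weights of $G_\ell$ on a Frobenius element. So $P_\p^{[e]}$ has at most $n_0$ distinct roots, with $n_0$ as in (\ref{n0}). We say that $\p\nmid N$ is \emph{separated} if it has exactly $n_0$. By Theorem \ref{known}(\ref{k3}), the separated primes have density one.

Let $\p$ be separated. Each root of the Frobenius polynomial of $A_i$ then has multiplicity $m_i$, and different $A_i$ have no root in common. Hence
\[
P_\p=\prod_{i=1}^sQ_i^{m_in_i},
\]
where the $Q_i\in\Z[T]$ are monic, separable, and pairwise coprime, with $\deg Q_i=(2\dim A_i)/m_i$. The $Q_i^{[e]}$ are also separable and pairwise coprime, so $P_\p^{[e]}$ has at least $s$ distinct irreducible factors. We say that a separated prime is \emph{typical} if there are exactly $s$.

\begin{lemma}\label{split}
If $\p$ is typical and $q_\p$ is a prime number, then $A_\p$ splits as in Theorem \ref{main}.
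\end{lemma}

\begin{proof}
By the choice of $e$, no ratio of two distinct roots of $P_\p$ is a root of unity. So, for each $j\geq1$, the map $\pi\mapsto\pi^j$ is a Galois-equivariant injection on the set of roots. Since the $Q_i^{[e]}$ are irreducible, it follows that the $Q_i^{[j]}$ are irreducible and pairwise distinct for every $j\geq1$. It also follows that $T^2-q_\p$ does not divide $P_\p$.

Honda--Tate theory over a prime field \cite[Lemma 2.1]{Zy14} now gives $A_\p\sim\prod_iB_i^{m_in_i}$, where $B_i$ has Frobenius polynomial $Q_i$. Over the extension of $\F_\p$ of degree $j$, the Frobenius polynomial of $B_i$ is $Q_i^{[j]}$. Thus the $B_i$ remain simple and pairwise non-isogenous over every finite extension.
\end{proof}

\subsection{Large values of $\ell$}\label{large}

Let $\Gamma_\ell$ be the image of $\bar\rho_\ell$. We call $\gamma\in\Gamma_\ell$ \emph{separated} if $\gamma^e$ has $n_0$ distinct eigenvalues in $\overline\F_\ell$. In this case, let $\lambda(\gamma)$ be the number of them that lie in $\F_\ell$. Otherwise, put $\lambda(\gamma)=0$. Let $r(\ell)$ be the number of $\Q$-algebra homomorphisms $E\to\Q_\ell$.

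\begin{lemma}\label{burnside}
For all sufficiently large $\ell$, depending on $A$, we have $\Avg_{\gamma\in\Gamma_\ell}\lambda(\gamma)\leq r(\ell)$.
\end{lemma}

\begin{proof}
By Theorem \ref{known}(\ref{k4}), we may assume that $\mathcal G_\ell$ is reductive and that $\Gamma_\ell$ has index less than $\ell$ in $G(\F_\ell)$, where $G$ is the special fiber of $\mathcal G_\ell$. Then $\Gamma_\ell$ contains every element of $\ell$-power order. Let $\widetilde G$ be the simply connected cover of the derived group of $G$. As $\widetilde G(\F_\ell)$ is generated by unipotent elements \cite[Theorem 12.4]{St}, its image lies in $\Gamma_\ell$. For any maximal torus $T$ of $G$ over $\F_\ell$, the product of this image with $T(\F_\ell)$ is $G(\F_\ell)$ \cite[Proposition 1.23]{DL}. Therefore
\begin{equation}\label{index}
\frac{|T(\F_\ell)\cap\Gamma_\ell|}{|\Gamma_\ell|}=\frac{|T(\F_\ell)|}{|G(\F_\ell)|}.
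\end{equation}

Fix a maximal torus of $G$ over $\F_\ell$ and lift it to a maximal torus of $\mathcal G_\ell$. This identifies the weights, the roots, and the Weyl group $W$ of $G$ with those of $G_\ell$. The group $\Gal(\overline\Q_\ell/\Q_\ell)$ acts on the weights through its unramified quotient, which is topologically generated by $\phi$. An element $\tau$ of this group sends $\Omega_\sigma$ to $\Omega_{\tau\sigma}$. Hence exactly $r(\ell)$ of the $W$-orbits of weights are stable under $\phi$.

Let $\gamma\in\Gamma_\ell$ be separated, and choose a maximal torus $T$ over $\F_\ell$ containing its semisimple part $\gamma_{\mathrm{ss}}$. Distinct weights take distinct values on $\gamma_{\mathrm{ss}}^e$. Every root is a difference of two weights, because the representation is faithful. So no root is trivial on $\gamma_{\mathrm{ss}}$, and the connected centralizer of $\gamma_{\mathrm{ss}}$ is $T$. This centralizer contains the unipotent part of $\gamma$, whence $\gamma\in T(\F_\ell)$. The $\ell$-th power map permutes the eigenvalues of $\gamma^e$ as the Frobenius permutes the weights of $T$. Thus $\lambda(\gamma)=h(T)$, where $h(T)$ is the number of weights of $T$ fixed by the Frobenius.

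Summing over $T$ and using (\ref{index}) and (\ref{weyl}), we find that
\[
\Avg_{\gamma\in\Gamma_\ell}\lambda(\gamma)\leq\frac1{|W|}\sum_{w\in W}\#\{\chi:w\phi\chi=\chi\}
=\sum_{\chi\,:\,\phi\chi\in W\chi}\frac1{|W\chi|}=r(\ell),
\]
where $\chi$ runs over the distinct weights.
\end{proof}

\subsection{Completing the proof}\label{complete}

\begin{proof}[Proof of Theorem \ref{main}]
We define two functions. For $\p\nmid N\ell$, put $\gamma=\bar\rho_\ell(\Frob_\p)$ and
\[
f_1(\p,\ell)\coloneqq\begin{cases}0&\text{if $\gamma$ is separated,}\\1&\text{otherwise,}\end{cases}
\qquad\qquad f_2(\p,\ell)\coloneqq\frac{\lambda(\gamma)}{2g}.
\]
For $\p\mid N\ell$, put $f_1=1$ and $f_2=0$. Both functions satisfy (a), with $K_\ell=K(A[\ell])$ and $m=4g^2$. The roots of $P_\p^{[e]}$ have absolute value $q_\p^{e/2}$. So, by Lemma \ref{roots}, both functions satisfy (b), with $D_\p=q_\p D(P_\p^{[e]})$ for $\p\nmid N$ and with $t$ depending only on $g$. Let $u_j$ and $v_j$ be the averages attached to $f_j$.

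By Lemma \ref{roots}, $u_1$ is the indicator function of the primes that are not separated, including those that divide $N$. The function $2gu_2$ vanishes at these primes, and at a separated prime it counts the distinct irreducible factors of $P_\p^{[e]}$. Since $s+1\leq2g$, it follows that
\begin{equation}\label{defect}
2g\big(u_1(\p)+u_2(\p)\big)-s\quad\text{is $0$ if $\p$ is typical, and is at least $1$ otherwise.}
\end{equation}

We now identify the limits in Proposition \ref{transfer}. For $f_1$ we have $\alpha_1=0$, as the separated primes have density one. For $f_2$, Lemma \ref{burnside} gives $2gv_2(\ell)\leq r(\ell)$ for all but finitely many $\ell$. Since $E$ is a product of $s$ number fields, $r(\ell)$ has mean $s$. Hence $\alpha_1=\beta_1\leq s/(2g)$ for $f_2$.

Let $y\geq2$ and $x=(\log N\log\log N)^2y^{8g^2+2}$. By (\ref{tu}), the average of (\ref{defect}) over $q_\p\leq x$ is $O_{g,d}(\eps(y))$. So the proportion of these primes that are not typical is $O_{g,d}(\eps(y))$.

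Take $y=c(\log\log N)^3$, where $c$ is large in terms of $g$ and $d$. Then $\eps(y)\ll c^{-1/3}$ by (\ref{eps}), so at least half of the primes of norm at most $x$ are typical. By (\ref{sum}) with $L=F=K$, there are $\gg x/\log x$ primes of norm at most $x$. At most $d\sqrt x$ of them have a norm that is not a prime number. Hence there is a typical prime $\p$ of prime norm with
\[
q_\p\leq x\ll_{g,d}(\log N)^2(\log\log N)^{24g^2+8}.
\]
Lemma \ref{split} finishes the proof.
\end{proof}

\subsection{An example}\label{example}

We show that the least prime in Theorem \ref{main} can be as large as a constant times $\log N$. Fix $g\geq2$, and let $z$ be large. For each odd prime $p\leq z$, choose a monic irreducible $h_p\in\F_p[T]$ of degree $g+1$, so that $h_p(T^2)$ is separable. Also choose three primes in $(z,2z]$.

By the Chinese remainder theorem, there is a monic $F\in\Z[T]$ of degree $2g+2$, with coefficients of size $e^{O(z)}$, that has the following properties.
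\begin{enumerate}
\item We have $F\equiv h_p(T^2)\pmod p$ for each odd prime $p\leq z$.
\item Modulo the three chosen primes, $F$ is separable, with factorization types $(2g+2)$, $(2g+1,1)$, and $(2,1,\dots,1)$, respectively.
\end{enumerate}
By (2), $F$ has Galois group $S_{2g+2}$. The Jacobian $A$ of $Y^2=F(T)$ therefore has $\End(A_{\overline\Q})=\Z$, by Zarhin's theorem \cite{Za}. Bounding the discriminant of $F$ gives $\log N\ll_gz$. By (1), the reduction of the curve at an odd prime $p\leq z$ is smooth and covers the curve $Y^2=h_p(T)$, which has genus $\lfloor g/2\rfloor$. So $A_p$ is not simple, and every odd prime of simple reduction exceeds $z\gg_g\log N$.

\section{A bound on the number of nonsurjective primes}\label{nonsurj}

In this section, $G$ denotes $\GSp_{2g}$ over $\F_\ell$, for an odd prime $\ell$. Its Weyl group $W$ is the group of signed permutations of $g$ letters.

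\subsection{Subgroups of the symplectic group}

A subgroup of $\GL_{2g}(\F_\ell)$ of order prime to $\ell$ lifts to characteristic zero. By Jordan's theorem on linear groups, it has an abelian normal subgroup whose index divides an integer $J$ that depends only on $g$.

We call $\gamma\in G(\F_\ell)$ \emph{generic} if $\Sym^2(\gamma^J)$ has $2g^2+1$ distinct eigenvalues. The representation $\mathfrak{sp}_{2g}$ of $G$ is a twist of $\Sym^2$ by a character. So the condition says that the $2g^2$ roots and the trivial character take distinct values on the semisimple part of $\gamma^J$. In this case $\gamma$ and $\gamma^J$ each have $2g$ distinct eigenvalues, and they have the same centralizer, a maximal torus $T_\gamma$.

The $\ell$-th power map acts on the eigenvalues of a generic $\gamma$ as a signed permutation, where two eigenvalues are paired if their product is the multiplier of $\gamma$. The resulting conjugacy class of $W$ is the one that classifies $T_\gamma$. We call it the \emph{type} of $\gamma$.

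\begin{lemma}\label{group}
Let $\ell$ be sufficiently large in terms of $g$. If a subgroup $\Gamma\subseteq G(\F_\ell)$ contains a generic element of every type, then it contains $\Sp_{2g}(\F_\ell)$.
\end{lemma}

\begin{proof}
Suppose first that $\ell\nmid|\Gamma|$. If $\gamma,\gamma'\in\Gamma$ are generic, then $\gamma^J$ and $\gamma'^J$ commute, so $T_\gamma=T_{\gamma'}$. This is impossible, since $W$ has more than one conjugacy class. Thus $\Gamma$ contains elements $\upsilon$ of order $\ell$. Let $\mathfrak n\neq0$ be the $\overline\F_\ell$-subspace of $\mathfrak{sp}_{2g}$ spanned by their logarithms. It is stable under $\Gamma$ and under the Frobenius map $\mathrm{Fr}$. Let $H$ be the identity component of its stabilizer in $G(\overline\F_\ell)$.

If $\gamma\in\Gamma$ is generic, then the eigenspaces of $\gamma$ on $\mathfrak{sp}_{2g}$ are the weight spaces of $T_\gamma$. Hence $T_\gamma$ stabilizes $\mathfrak n$, so $T_\gamma\subseteq H$. An element of trivial type gives a split maximal torus $T\subseteq H$. Any other $T_\gamma$ equals $aTa^{-1}$ for some $a\in H$. Then $a^{-1}\mathrm{Fr}(a)$ lies in $N_H(T)$, and its image in $W$ represents the type of $\gamma$. So the subgroup $N_H(T)/T$ meets every conjugacy class of $W$. By Jordan's lemma on derangements, it equals $W$. (This use of Jordan's lemma follows \cite{Zy14}.)

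The group $N_H(T)/T$ is the Weyl group of the reductive quotient of $H$, and each reflection in it comes from a root of that quotient. These roots are weights of $T$ on $\Lie H$, and hence are roots of $G$. It follows that every root of $G$ occurs in $\Lie H$, so $H=G$. As $\mathfrak{sp}_{2g}$ is an irreducible representation of $G$ in odd characteristic, we conclude that $\mathfrak n=\mathfrak{sp}_{2g}$.

Let $S\subseteq\Sp_{2g}$ be the algebraic group generated by the one-parameter subgroups $\tau\mapsto\exp(\tau\log\upsilon)$. Its Lie algebra contains $\mathfrak n$, so $S=\Sp_{2g}$. For $\ell$ large in terms of $g$, Nori's theorem \cite[Theorem B]{No} says that the elements of order $\ell$ in $\Gamma$ and in $S(\F_\ell)$ generate the same group. Since $\Sp_{2g}(\F_\ell)$ is generated by transvections, it lies in $\Gamma$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{surj}]
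Fix a conjugacy class $C$ of $W$, and put $\theta=|C|/|W|$. Let $f(\p,\ell)=1$ if $\ell$ is odd, $\p\nmid N\ell$, and $\bar\rho_\ell(\Frob_\p)$ is generic of type $C$. Let $f(\p,\ell)=0$ otherwise. Property (a) holds with $K_\ell=K(A[\ell])$.

To check (b), let $\p\nmid N$, and let $\pi_1,\dots,\pi_{2g}$ be the roots of $P_\p$. Let $S_\p\in\Z[T]$ be the monic polynomial with roots $(\pi_i\pi_j)^J$ for $i\leq j$. Take $D_\p=2q_\p D(P_\p)D(S_\p)$, and let $L_\p$ be the splitting field of $P_\p$. Suppose that $\ell\nmid D_\p$. By Lemma \ref{roots}, $\bar\rho_\ell(\Frob_\p)$ is generic exactly when $S_\p$ has $2g^2+1$ distinct roots. Its multiplier is $q_\p$ modulo $\ell$. So when it is generic, its type is that of the Frobenius at $\ell$ acting on the $\pi_i$, paired by $\pi\mapsto q_\p/\pi$. Thus $f$ is doubly Frobenian, of a type that depends only on $g$.

For odd $\ell$, the number $v(\ell)=v_C(\ell)$ is the proportion of the image of $\bar\rho_\ell$ that is generic of type $C$. For large $\ell$ this image is $G(\F_\ell)$, and (\ref{weyl}) gives $v_C(\ell)\leq|C|/|W|$ for every class $C$. The elements that are not generic lie on a proper closed subvariety of $\GSp_{2g}$ defined over $\Z$, so $\sum_Cv_C(\ell)=1-O_g(1/\ell)$. Therefore $v(\ell)\to\theta$, and $\beta_k=\theta^k$ in Proposition \ref{transfer}. Applying (\ref{tv}) with $k=1$ and $k=2$, we obtain
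\[
\Avg_{\ell\leq y}\big(v(\ell)-\theta\big)^2\ll_{g,d}\eps(y).
\]
Since $\theta\geq1/|W|$, the number of primes $\ell\leq y$ with $v(\ell)=0$ is
\[
\ll_{g,d}\frac{y}{\log y}\,\eps(y)=\sqrt y\,\log(y\log N).
\]

Summing over $C$ and applying Lemma \ref{group}, we see that the image of $\bar\rho_\ell$ contains $\Sp_{2g}(\F_\ell)$ for all but $O_{g,d}(\sqrt y\log(y\log N))$ primes $\ell\leq y$. The multiplier of $\bar\rho_\ell$ is the cyclotomic character, which is surjective unless $K\cap\Q(\zeta_\ell)\neq\Q$. The fields $\Q(\zeta_\ell)$ are linearly disjoint, so this happens for at most $\log_2d$ primes. This proves the first assertion.

For the second, take $y=c(\log\log N\cdot\log\log\log N)^2$, with $c$ large in terms of $g$ and $d$. The bound just obtained is then smaller than the number of primes up to $y$.
\end{proof}

\end{document}
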